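# Infinite energy cascade for the quintic nonlinear Schrödinger equation on the circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation
$$i\partial_tu+\partial_x^2u=f_1|u|^2u+f_2|u|^4u,\qquad x\in\mathbb S^1,\quad f_2\neq0,$$
which includes the quintic NLS with either sign. For every $s>1$ we construct solutions which start arbitrarily close to $0$ in $H^s$ and whose $H^s$ norm tends to infinity. This answers Bourgain's question on unbounded Sobolev orbits for these one-dimensional equations. The solutions follow an infinite chain of partially hyperbolic invariant tori. They pass from one torus to the next by Arnold diffusion, driven by the separatrix of a resonant beating.

## 1. Introduction

### 1.1. General introduction

Let $\mathbb S^1=\mathbb R/2\pi\mathbb Z$ and $f_1,f_2\in\mathbb R$. Our subject is
$$i\partial_tu+\partial_x^2u=f_1|u|^2u+f_2|u|^4u,\qquad (t,x)\in\mathbb R\times\mathbb S^1. \tag{1.1}$$
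Small $H^1$ solutions are global and bounded in $H^1$. Bourgain [5] asked whether higher Sobolev norms of a periodic NLS solution can be unbounded. For $f_2=0$, the conservation laws of the integrable equation bound every Sobolev norm of positive integer order. For the quintic equation there are polynomial upper bounds [6].

Grébert and Thomann [12] showed that the quintic term does move energy: four resonant modes beat like a pendulum. Haus and Procesi [15] continued such beatings for all time. Much else that is known about small solutions concerns stability. There are invariant tori of finite and infinite dimension [3, 4, 16], and long-time stability results near zero and near plane waves [2, 10].

More instability is known in higher dimension. Arbitrarily large finite growth on $\mathbb T^2$ was proved in [9] and extended to higher powers in [13]. Unbounded orbits were found on $\mathbb R\times\mathbb T^2$ in [14], and recently for the cubic equation on the square torus by Chen [7, 8]. These constructions use resonant rectangles, which do not exist in one dimension.

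### 1.2. The main result

**Theorem 1.1.** *Let $f_2\ne0$. There is $\rho_0>0$ such that for all $s>1$, $\rho\in[0,\rho_0]$ and $\eta>0$, equation (1.1) has a solution $u\in C(\mathbb R;H^s)$ with*
$$\|u(0)-\sqrt\rho\,\|_{H^s}<\eta,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^s}=+\infty .$$

Thus, within the family (1.1), only the integrable equations have no small unbounded orbit. Taking functions of $k\cdot x$, with $k$ in the dual lattice, gives the following.

**Corollary 1.2.** *The same statement holds on every flat torus of every dimension.*

The datum depends on $s$, and we obtain no rate of growth.

Here is the difficulty. Modes of frequency $N$ and $H^s$ size one have actions $N^{-2s}$, so six of them exchange energy at rate $N^{-4s}$. The low modes detune this resonance by $\gamma_2N^{-2}$, which is much larger. We overcome this by adding six modes of frequency $\lambda\ll N$ which form a pendulum, as in [12]. Each trip along its separatrix perturbs $\gamma_2$ and so gives a small kick to the actions at frequency $N$. The waiting times at the saddle select the directions of these kicks.

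This is Arnold's mechanism [1], and we compute the kicks in the manner of Neishtadt [17]. Passing through ever larger tori, with a tree of resonances at each step, is also the scheme of Chen [7, 8], whose tori come from the integrable equation. Ours must be built by KAM theory. Successive enlargement of KAM tori appears in [3].

### 1.3. Plan of the paper

Section 2 selects the frequencies. Section 3 gives a normal form near an invariant torus, and Section 4 studies the resulting model. Section 5 builds the next torus. Section 6 connects the tori and proves Theorem 1.1. The appendix proves the KAM theorem that we use.

## 2. Preliminaries: arithmetic

**Definition 2.1.** A *forest* is a finite set $\Lambda$ with vectors $\alpha_i\in\mathbb Z^\Lambda$, called *reactions*, whose supports cover $\Lambda$. Each reaction has three entries $1$, three entries $-1$ and no other nonzero entry. Each index lies in at most two supports, and each support meets the union of the earlier ones in at most one index.

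Write $\beta\equiv\beta'$ if $\beta-\beta'$ is an integer combination of reactions. For $n\in\mathbb R^\Lambda$ put
$$\pi_\beta=\sum\beta_jn_j,\qquad E_\beta=\sum\beta_jn_j^2,\qquad\delta_\beta=\sum\beta_jn_j^{-2}.$$
Let $\mathcal V$ be the variety on which all $\pi_{\alpha_i}$ and $E_{\alpha_i}$ vanish. With $\mathrm j=e^{2i\pi/3}$, the two triples of a reaction are
$$t+2\operatorname{Re}(\mathrm j^lzw),\qquad t+2\operatorname{Re}(\mathrm j^lz\bar w),\qquad l=0,1,2, \tag{2.1}$$
where $z,w\in\mathbb C$. The number $t$ is determined by the index shared with earlier reactions, and is free if there is none. In the basis $(1,\mathrm j)$, this parametrizes $\mathcal V$ by polynomials with integer coefficients.

**Lemma 2.2.** *Let $\beta\in\mathbb Z^\Lambda$. If $\pi_\beta=0$ on $\mathcal V$, then $\beta\equiv0$. If $E_\beta$ agrees on $\mathcal V$ with a quadratic form of rank at most $2$, then $\beta\equiv\beta_1e_a+\beta_2e_b$ for some $a,b\in\Lambda$.*

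*Proof.* Any $m\ge1$ reactions cover at least $6m-2(m-1)\ge6$ indices exactly once. So a real combination of reactions with at most five non-integer entries has integer coefficients.

The space $\mathcal L=\bigcap\ker\pi_{\alpha_i}$ is a product of lines and of copies of $\mathbb C^2$. Inside it, $\mathcal V$ is the product of these lines and of the cones $|Z_1|=|Z_2|$. Hence $\mathcal V$ spans $\mathcal L$, which gives the first claim. Moreover, a quadratic form on $\mathcal L$ vanishing on $\mathcal V$ is a combination of the $E_{\alpha_i}$.

For the second claim, $E_{\beta'}$ therefore has rank at most $2$ on $\mathcal L$ for some $\beta'=\beta+\sum t_i\alpha_i$. Let $S$ be the support of $\beta'$. Let $k$ be the dimension of the space of combinations of reactions supported in $S$. The rank is at least $|S|-2k$.

Suppose $k\geq1$. These combinations involve $m\ge k$ reactions, covering at least $5m+1$ indices. Each such index outside $S$ imposes a relation between two coefficients, and these relations are independent because there is no cycle. Thus $|S|\ge5m+1-(m-k)\ge5k+1$, a contradiction. So $k=0$ and $|S|\le2$, and the $t_i$ are integers. ∎

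An *exchange* is a triple $(\beta,k,k')$ with
$$\beta\equiv j(e_a-e_b),\quad a\ne b,\quad |j|\ge2,\quad k-k'=j(n_a-n_b),\quad k+k'=n_a+n_b.$$
Its *detuning* is $\delta_\beta-k^{-2}+k'^{-2}$.

**Lemma 2.3.** *For each $R$ there is a residue class of integer parameters in (2.1), modulo some $Q$, on which the following holds for $|\beta|\le R$ and $k,k'\in\mathbb Z$.*

1. *If $\sum\beta_j=2$, $k+k'=\pi_\beta$ and $k^2+k'^2=E_\beta$, then $k,k'$ are among the $n_j$.*
2. *If $\sum\beta_j=0$, $k-k'=\pi_\beta\ne0$ and $k^2-k'^2=E_\beta$, then either $k,k'$ are among the $n_j$, or $(\beta,k,k')$ is an exchange.*

*Proof.* In the first case $2E_\beta-\pi_\beta^2=(k-k')^2$. Suppose that $2E_\beta-\pi_\beta^2$ is the square of a polynomial in the parameters. That polynomial is homogeneous of degree one in the variables $t,z$, and is invariant under each scaling $(z,w)\mapsto(cz,w/c)$, $c>0$. So it is linear in $n$, and Lemma 2.2 applies. We get $2E_\beta-\pi_\beta^2=\beta_1\beta_2(n_a-n_b)^2$, which forces $\beta\equiv e_a+e_b$, possibly with $a=b$.

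If it is not such a square, Hilbert's irreducibility theorem gives an integer point where its value is not a square. This value is a non-residue modulo infinitely many primes.

In the second case, suppose that the polynomial $\pi_\beta$ divides $E_\beta$. The quotient is again linear in $n$, and Lemma 2.2 concludes. If it does not, note that $\pi_\beta$ has degree at most one in each parameter. Its irreducible factors are therefore distinct and have Zariski dense rational zeros. So $\pi_\beta=0\ne E_\beta$ at some rational point, and hence modulo all large primes.

Choose a different prime for each $\beta$ to be excluded, and apply the Chinese remainder theorem. ∎

**Lemma 2.4.** *Let $s>1$ and $\eta_0>0$. There are a forest $(\Lambda_B;\alpha_1,\dots,\alpha_r)$, a positive vector $I^0$, and a nonempty bounded open set $\mathcal U\subset\mathcal V$ with the following properties. Put $I(\xi)=I^0+\sum\xi_i\alpha_i$. For each $n\in\mathcal U$ there is $\xi^1\in[-1,1]^r$ with*
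$$\sum\xi^1_i\delta_{\alpha_i}=0,\qquad \tfrac12<\sum|n_j|^{2s}I_j^0<2,\qquad\sum|n_j|^{2s}I_j(\xi^1)<\eta_0^2 .$$
*The numbers $I_j(\xi^1)$, $|n_j|$ and $|\delta_{\alpha_r}|$ have a positive lower bound on $\mathcal U$.*

*Proof.* Start from a root of frequency $1$. To an index of frequency $n$, attach the reaction $(n,0,0)\to(2n/3,2n/3,-n/3)$, with five new indices and entries $1$ on the right. Repeat on the three products. After $l$ generations the sum of $|n_j|^{2s}$ over the leaves is $((2\cdot4^s+1)/9^s)^l$, which tends to $0$.

Let $I^0$ be $1$ on the root and on the indices of frequency $0$, and add a small constant everywhere. Taking all $\xi_i^1=1$ removes these units and puts one on each leaf. Perturb the frequencies within $\mathcal V$ so that none vanishes.

Finally add a disjoint reaction $\alpha_r$ with $I^0=1$ and $\delta_{\alpha_r}\ne0$, and scale its frequencies down. Then $|\delta_{\alpha_r}|$ is large, and the first condition defines a small $\xi_r^1$. ∎

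Let $\Lambda=\Lambda_A\sqcup\Lambda_B$, where $\Lambda_A$ is the support of one more reaction $\alpha_0$.

**Proposition 2.5.** *Fix $R$, $\sigma_0\in\mathbb R$ and $C_1\ge10$. For large $\lambda$ there are $N\asymp\lambda^{C_1}$ and integer points $n\in\mathcal V$ satisfying Lemma 2.3, with $n_j=N\hat n_j$ on $\Lambda_B$ and $n_j/\lambda\to\hat n_j$ on $\Lambda_A$. Here $\hat n$ is fixed, $\hat n|_{\Lambda_B}\in\mathcal U$, and:*

1. *Let $|\beta|\le R$, with $\beta$ supported in $\Lambda_A$ or in $\Lambda_B$. At $\hat n$ we have $\pi_\beta\ne0$ unless $\beta\equiv0$, and $E_\beta\ne\pi_\beta^2$ unless $\beta\equiv0$ or $\beta\equiv e_j$. For an exchange, $k$, $k'$ and the detuning are nonzero. If $\beta\ne0$ is supported in $\Lambda_B$, then $\delta_\beta\ne0$.*
2. *$\sum\alpha_{0j}(n_j-\sigma_0)^{-2}=O(\lambda^{-7/2})$ and $|\sum\alpha_{0j}n_j^{-3}|\asymp\lambda^{-3}$.*

*Proof.* On $\Lambda_B$, none of the functions in (1) vanishes identically. For the polynomials this follows from Lemma 2.2. For the others, translate all frequencies together and look at the poles. Choose a generic direction given by parameters in the residue class, and multiply the variables $t,z$ by a large integer congruent to $1$ modulo $Q$.

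On $\Lambda_A$, the products of the two triples (2.1) are $P_\pm=t^3-At+B_\pm$, where $A=3|zw|^2$, $B_+=2\operatorname{Re}(z^3w^3)$ and $B_-=2\operatorname{Re}(z^3\bar w^3)$. Then
$$\delta_{\alpha_0}=\frac{(B_--B_+)\,\mathcal G}{(P_+P_-)^2},\qquad\mathcal G=(3t^2-A)^2(P_++P_-)-6tP_+P_- .$$
At $t=0$ we have $\mathcal G=4A^2\operatorname{Re}z^3\operatorname{Re}w^3$. For imaginary $w$ this vanishes, and $\partial_t\mathcal G=6B_+^2-2A^3<0$.

Fix a generic $w$ in the residue class, with argument near $\pi/2$. Then $\mathcal G$ has a simple zero $t=\mathfrak t(z)$, analytic and homogeneous of degree one on $\mathbb C^*$. It vanishes on exactly three lines. A quadratic form vanishing on a piece of its graph would vanish on the whole graph. It would then be divisible by $t$, and so be zero.

Hence the polynomial conditions in (1) exclude only finitely many directions of $z$. The same holds for the detuning of an exchange, which on the graph equals
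$$j(n_b^2-n_a^2)\big((n_an_b)^{-2}-(kk')^{-2}\big).$$

Since $\mathfrak t$ is not linear, there is an allowed $z_0$ with $B_+\ne B_-$, with $\partial_1\mathfrak t(z_0)$ rational and with $\partial_1^2\mathfrak t(z_0)\ne0$. Choose a positive multiple $Q'$ of $Q$ with $Q'\partial_1\mathfrak t(z_0)\in Q\mathbb Z$. Consider the points $z=\lambda z_0+O(1)+lQ'$ of the residue class, for $0\le l\le C\sqrt\lambda$. Along them, $\mathfrak t(z)$ modulo $Q$ makes a full turn in steps $O(\lambda^{-1/2})$. So $t-\sigma_0-\mathfrak t(z)=O(\lambda^{-1/2})$ for some $(t,z)$ in the class, and (2) follows. ∎

Separating the two scales in (1), we obtain, for $|\beta|\le R$ and integers $|e|\lesssim\lambda^{1/4}$,
$$\begin{aligned}&|\pi_\beta|\gtrsim\lambda&&\text{unless }\beta\equiv0,\\ &|E_\beta-(\pi_\beta+e)^2|\gtrsim\lambda&&\text{unless }\beta\equiv0,\text{ or }\beta\equiv e_j\text{ and }e=0.\end{aligned}\tag{2.2}$$
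If $\beta$ is supported in $\Lambda_B$ and $|e|\lesssim\lambda$, the same holds with lower bound $N$.

## 3. The normal form

### 3.1. Hamiltonian formulation

Write $\langle G\rangle$ for the mean over $\mathbb S^1$, $\tilde G=G-\langle G\rangle$, and $D=\partial_u\partial_{\bar u}$. Put
$$F=\tfrac12f_1|u|^4+\tfrac13f_2|u|^6,\qquad V=DF,\qquad W=\partial_{\bar u}^2F,\qquad g=D^3F=12f_2 .$$
The Hamiltonian is $H=\langle|u_x|^2+F\rangle$.

We use coordinates $\theta\in\mathbb T^d$ and $X=(y,p,q,\zeta)\in\mathbb R^d\times\mathbb R^{2d'}\times\ell^1(\mathbb Z')$, with $\mathbb Z\setminus\mathbb Z'$ finite. Hamilton's equations are
$$\dot\theta=-\partial_yH,\quad\dot y=\partial_\theta H,\quad\dot p=\partial_qH,\quad\dot q=-\partial_pH,\quad i\dot\zeta_k=\partial_{\bar\zeta_k}H .$$
The symmetry $u\mapsto e^{i\chi}u(\cdot+x)$ acts by $\theta\mapsto\theta+\chi\mathbf 1+x\mathfrak p$ and $\zeta_k\mapsto e^{i(\chi+kx)}\zeta_k$, for some $\mathfrak p\in\mathbb Z^d$. All our Hamiltonians are invariant, and all our maps equivariant, under this action. For $0\le\nu\le1$ let
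$$\|X\|_\nu=|y|+|p|+|q|+\|\zeta\|_{\ell^1}+\nu\,\||k|^s\zeta_k\|_{\ell^2}.$$
So $\|\cdot\|_0$ is the $\ell^1$ norm and $\|\cdot\|_1$ is equivalent to the $H^s$ norm.

**Lemma 3.1.** *Consider an equivariant map which is bounded and holomorphic for $|\operatorname{Im}\theta|<\sigma$ and $\|X\|_0<r$, or the vector field of such an invariant function. On a smaller ball it is bounded and Lipschitz for $\|\cdot\|_\nu$, uniformly in $\nu$. Its part of degree at least two is $O(\|X\|_0\|X\|_\nu)$ whenever $\|X\|_0$ is small. The exponent $s$ may be replaced by any other positive exponent.*

*Proof.* By Cauchy's estimate, its Taylor–Fourier coefficients of degree $n$, as symmetric tensors, are $O(C^ne^{-\sigma|\ell|})$. Conservation of momentum makes each term a convolution, and Young's inequality applies. ∎

Conversely, bounded coefficients define a bounded polynomial on $\ell^1$, as in [12]. So homological equations can be solved coefficient by coefficient. Identities involving the unbounded quadratic part of $H$ are understood on $H^1$.

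### 3.2. Admissible tori

Let $\Pi=\frac14V^2-\frac12|W|^2$. Define the functionals
$$\Gamma_0=\langle V\rangle,\qquad\Gamma_2=\langle\Pi\rangle-\tfrac14\langle V\rangle^2,\qquad\Gamma_3=-\tfrac14\langle\tilde V\partial_x^{-1}\tilde V_t\rangle-\tfrac i2\langle W\bar W_x\rangle,$$
where $V_t$ is computed from (1.1), and
$$\kappa=\tfrac14\langle D^2F\rangle,\qquad\kappa'=\tfrac14\langle D^2\Pi\rangle-\tfrac18g\langle V\rangle,\qquad g'=\langle D^3\Pi\rangle .$$
At $u=\sqrt\rho$, with $c_\rho=f_1\rho+2f_2\rho^2$, we find
$$\Gamma_2=-\tfrac12c_\rho^2,\qquad\kappa=\tfrac12f_1+3f_2\rho,\qquad\kappa g'-\kappa'g=6f_2(2f_1^2+18f_1f_2\rho+63f_2^2\rho^2). \tag{3.1}$$
These are nonzero for small $\rho>0$.

Fix such a $\rho$, and a small $H^1$ neighbourhood $\mathcal N$ of the circle $\{e^{i\chi}\sqrt\rho\}$. We take $\mathcal N$ so small that the three quantities (3.1) remain nonzero when each functional is replaced by any average of its values on $\mathcal N$.

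**Definition 3.2.** An invariant torus $\mathcal T\subset\mathcal N$ is *admissible* if it is $\{X=0\}$ in an analytic, symplectic, equivariant chart $u=\Phi(\theta,X)$ of $\ell^1$ with the following properties. First,
$$H\circ\Phi=\text{const}+\omega\cdot y+\tfrac12\mathsf Ty\cdot y+\sum\mu_ip_iq_i+\sum\Omega_k|\zeta_k|^2+O(X^3). \tag{3.2}$$
The $\mu_i>0$ are distinct, $\Omega_k-k^2$ is bounded, and the last term is bounded and holomorphic near the torus. Let $[G](y)$ be the mean in $\theta$ of $G(\Phi(\theta,y,0))$, and put $\gamma_j=[\Gamma_j](0)$. Then, for some $c,\tau_0>0$:

* (A1) $\sup_{\theta,k}\|e^{-ikx}\partial_{\zeta_k}\Phi(\theta,0)-1\|_{\ell^1}<1/2$.
* (A2) Take any invariant monomial made of $e^{i\ell\cdot\theta}$ and at most two factors $\zeta_k,\bar\zeta_k$, other than $1$ and $|\zeta_k|^2$. Its divisor $\ell\cdot\omega+\sum\pm\Omega_k$ has modulus at least $c(1+|\ell|)^{-\tau_0}$.
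* (A3) $\operatorname{dist}(\ell\cdot(\omega-\gamma_0\mathbf 1),\mathbb Z)\ge c|\ell|^{-\tau_0}$ for $\ell\ne0$.
* (A4) The matrix $\mathsf T-\mathbf 1\otimes\partial_y[\Gamma_0](0)$ is invertible.

The torus is *tunable* if also $\partial_y([\Gamma_3]/[\Gamma_2])(0)\ne0$.

Once a torus is fixed, $\kappa,\kappa',g'$ denote means over it. Put $\mu=\min\mu_i$. Let $W^u(\mathcal T)$ be the set of solutions whose $H^s$ distance to some orbit in $\mathcal T$ is $O(e^{\mu t/2})$ as $t\to-\infty$. If $d'=0$, it consists of the orbits in $\mathcal T$.

**Example 3.3.** The circle of plane waves is admissible for almost every small $\rho$. To see this, write
$$u=e^{i\theta}\Big(\big(\rho+y'-\textstyle\sum|w_k|^2\big)^{1/2}+\sum_{k\ne0}w_ke^{ikx}\Big).$$
The part of $H$ quadratic in $w$ is $\sum(k^2+c_\rho)|w_k|^2+c_\rho\operatorname{Re}\sum w_kw_{-k}$. A linear symplectic map $w\mapsto w'$ near the identity diagonalizes it. Set $\zeta_k=e^{i\theta}w'_k$ and $y=y'-\sum|\zeta_k|^2$. Then $\Omega_k-\omega=(k^4+2c_\rho k^2)^{1/2}$ and $\omega-\gamma_0=-c_\rho$. Conditions (A1)–(A4) hold whenever $c_\rho$ is Diophantine.

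**Lemma 3.4.** *Let $u$ solve (1.1). Let $\zeta Ae^{ikx}+\bar\zeta\bar Be^{-ikx}$ solve the linearized equation for every solution $\zeta$ of $i\dot\zeta=(k^2+\varpi(t))\zeta$, where $\varpi$ is real. Assume that $A=e^{-iS}$, that $\langle|A|^2-|B|^2\rangle=1$, and that $u,S,B,\varpi$ and their derivatives are bounded. Then $B=O(k^{-2})$, both $S_x$ and $\operatorname{Im}S$ are $O(k^{-1})$, and*
$$\varpi=\Gamma_0+\Gamma_2k^{-2}+\Gamma_3k^{-3}-\partial_t\langle\operatorname{Re}S\rangle+O(k^{-4}).$$
*The constants are polynomial in finitely many of the assumed bounds.*

*Proof.* The linearized equation reads
$$\begin{aligned}2k^2B&=-\bar WA+2ikB_x+B_{xx}-(V+\varpi)B-iB_t,\\ S_t+\varpi&=iS_{xx}+S_x^2-2kS_x+V+WB/A .\end{aligned}$$
Iterating the first equation, and the mean-free part of the second, gives
$$B=-\frac{\bar WA}{2k^2}-\frac{i(\bar WA)_x}{2k^3}+O(k^{-4}),\qquad S_x=\frac{\tilde V}{2k}+\frac{i\tilde V_x-\partial_x^{-1}\tilde V_t}{4k^2}+O(k^{-3}).$$
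The normalization then bounds $\operatorname{Im}S$. The mean of the second equation is the stated formula. ∎

The proof is algebraic, so it also applies coefficientwise to truncated power series. On an admissible torus, (A1) provides $S$, and symplecticity gives the normalization. By equivariance, derivatives in $x$ are derivatives in $\theta$, so they are bounded uniformly in $k$. Averaging in $\theta$ gives
$$\Omega_k=k^2+\gamma_0+O(k^{-2}). \tag{3.3}$$

### 3.3. The Birkhoff procedure

Fix an admissible torus $\mathcal T$. We excite new modes in one of two ways.

* **Case I.** The set $\Lambda$ has one element and no reaction. Its frequency is a large integer $\lambda=N$.
* **Case II.** The torus is tunable, and $\Lambda,n$ are given by Proposition 2.5 with $\sigma_0=\gamma_3/(2\gamma_2)$.

The order $R$ of the normal form is fixed and large. Section 2 is used with a still larger order, depending on $R$. Then $\lambda\to\infty$.

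We write $O^*(G)$ for $O(\lambda^{C_0}G)$ with $C_0$ depending only on $s$. A quantity is *negligible* if it is $O^*(N^{-c})$ with $c=c(s)>0$. We choose $C_1=C_1(s)$ so large that negligible quantities remain $o(1)$ after multiplication by any of the factors $O^*(1)$ below.

The *inner* variables are $y$ and $\zeta_j:=\zeta_{n_j}$ for $j\in\Lambda$. We write $a$ for those in $\Lambda_A$ and $b$ for those in $\Lambda_B$. The *outer* variables are $p$, $q$ and the remaining modes, which we call $z_k$.

For a monomial, let $\ell$ be its frequency in $\theta$, and let $\beta_j$ be its degree in $\zeta_j$ minus its degree in $\bar\zeta_j$. In notation such as $a^{\alpha_0}$, a negative exponent means a power of the conjugate. A monomial is *resonant* if $\ell=0$ and one of the following holds:

* $\beta\equiv0$, and the outer factor is $1$, $p_iq_i$ or $|z_k|^2$;
* the outer factor is $\bar z_kz_{k'}$, and $(\beta,k,k')$ is an exchange.

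**Proposition 3.5.** *There is a canonical map $\tau=\mathrm{Id}+O(X^2)$ such that*
$$H\circ\Phi\circ\tau=Z+H_3+O(X^{R+1})+O(\lambda^{-\infty}).$$
*Here $Z$ consists of resonant monomials of degree at most $R$, and $H_3$ is at least cubic in the outer variables. Apart from the quadratic part of $Z$, everything is bounded uniformly in $\lambda$ on a fixed complex neighbourhood.*

*Proof.* Put the harmonics $|\ell|>\lambda^{c'}$, with $c'>0$ small, into the last term. We claim that every remaining nonresonant monomial with at most two outer factors has a divisor $\gtrsim(1+|\ell|)^{-\tau_0}$.

This is clear if it contains $p$ or $q$ other than through $p_iq_i$. If $\beta\equiv0$, it follows from (A2) and (3.3).

Let $\beta\not\equiv0$. By (2.2) and conservation of momentum, some outer frequency exceeds $\lambda^{1/4}$ in modulus. If only one does, (2.2) shows that the divisor is $\gtrsim\lambda$. If two do, conservation of mass and (3.3) show that the divisor is
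$$\ell\cdot(\omega-\gamma_0\mathbf 1)+(E_\beta\pm k^2\pm k'^2)+O(\lambda^{-1/2}).$$
For $\ell\ne0$ we use (A3). For $\ell=0$ the integer is nonzero by Lemma 2.3.

Now remove these monomials by Lie transforms, degree by degree. A bracket with $\frac12\mathsf Ty\cdot y$, or with a term $O(X^3)$, raises the degree. ∎

### 3.4. Description of the resonant normal form

Let $Z^0$ and $\Psi$ be the restrictions of $Z$ and $\Phi\circ\tau$ to zero outer variables. Let $\mathcal D$ be the derivative along the flow of $Z^0$. For a series $G$, let $G^\natural$ be its part with $\ell=0$ and $\beta\equiv0$. This projection commutes with $\mathcal D$. For a functional $G$ we put $G^\natural=(G\circ\Psi)^\natural$. We have
$$Z^0=Z_A(y,a)+\sum_{j\in\Lambda_B}\Omega_{n_j}(y,a)|b_j|^2+Z_B+2\operatorname{Re}\sum_{i\ge1}G_i(y,a)\,b^{\alpha_i}+O(b^8),$$
where $Z_B=O(b^4)$ depends on $b$ only through the $|b_j|^2$. For an outer mode, $\Omega_k(y,a)$ is the coefficient of $|z_k|^2$ at $b=0$.

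Consider a real resonant series $G$ at $y=0$, $b=0$, with quartic part $G_4$. Let $g_G$ be the real part of the coefficient of $a^{\alpha_0}$, and set $\kappa_G=-\frac1{12}(\sum\alpha_{0j}\partial_{|a_j|^2})^2G_4$.

**Proposition 3.6.** *After a canonical rotation of the inner modes, the following hold coefficientwise, up to degree $R-2$.*

1. *At $a=b=0$: $\ \Omega_k=k^2+\Gamma_0^\natural+\Gamma_2^\natural k^{-2}+\Gamma_3^\natural k^{-3}+O(k^{-4})+O(\lambda^{-\infty})$.*
2. *At $b=0$, for $k=n_j$ with $j\in\Lambda_B$: $\ \Omega_k=k^2+\Gamma_0^\natural+\Gamma_2^\natural k^{-2}+O^*(N^{-3})$. For outer $|k|\gtrsim N$ this holds up to a $\mathcal D$-derivative.*
3. *Up to degree two in $\zeta$: $\ \partial Z^0/\partial|\zeta_j|^2=n_j^2+\Gamma_0^\natural-2(\kappa+O(y))|\zeta_j|^2+o(1)$.*
4. *The coefficient of $a^{\alpha_0}$ in $Z_A$ is $g+o(1)$. For $i\ge1$, $G_i=g+\mathcal D\chi_i+O^*(N^{-1})$, where $\chi_i(y,a)$ is resonant with bounded coefficients.*
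5. *In Case II, $G=\Gamma_2^\natural$ satisfies $\kappa g_G-\kappa_Gg=\kappa g'-\kappa'g+o(1)$.*
6. *In Case I, the coefficient of $|\zeta|^2$ is $O(1)$ in $\Gamma_2^\natural$, and is $2f_2^2\lambda\,[\langle|u|^6\rangle](0)+O(1)$ in $\Gamma_3^\natural$.*

*Proof.* **Frequencies.** No term of $Z$ couples the mode $k$ linearly to another mode if $a=b=0$, or if $b=0$ and $|k|\gtrsim N$. So the derivative of $\Phi\circ\tau$ in that mode has the form of Lemma 3.4. The bounds are $O(1)$ in the first situation and $O^*(1)$ in the second. The term $\mathcal D\langle\operatorname{Re}S\rangle^\natural$ vanishes when $a=0$, which gives (1).

For an inner mode, regard $\langle\operatorname{Re}S_j\rangle^\natural$ as a function of $y$ if $j\in\Lambda_A$, and of $(y,a)$ if $j\in\Lambda_B$. The flows of $\langle\operatorname{Re}S_j\rangle^\natural|\zeta_j|^2$ rotate the modes and preserve the form of Proposition 3.5. We use them, first on $\Lambda_A$ and then on $\Lambda_B$, to make these functions vanish. This gives (2).

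From now on let either $\Lambda'=\Lambda$ and $\epsilon=\lambda^{-1}$, or $\Lambda'=\Lambda_B$ and $\epsilon=O^*(N^{-1})$. For $j,j'\in\Lambda'$, Lemma 3.4 shows that $\mathcal D\langle\operatorname{Re}(S_j-S_{j'})\rangle=O(\epsilon)$. Its resonant part being zero, the divisor bounds give
$$S_j-S_{j'}=O(\epsilon). \tag{3.4}$$

**Profiles.** The series $\Psi$ solves (1.1) with $\partial_t$ replaced by $\mathcal D$. By equivariance, each of its monomials carries a single spatial frequency $k$. The equation shows that the coefficient of a monomial, multiplied by the difference between its time frequency and $k^2$, is bounded. By (2.2),
$$\Psi=U+\sum_{j\in\Lambda'}A_je^{in_jx}+O(\epsilon).$$
Here $U$ collects the monomials with $\beta|_{\Lambda'}\equiv0$. The series $A_j$ is independent of $x$ and has $\beta|_{\Lambda'}\equiv e_j$.

Put $M_l=\sum|A_j|^{2l}$. For a polynomial $G(u,\bar u)$, Taylor's formula shows that the part of $G(\Psi)$ with $\beta|_{\Lambda'}\equiv0$ is
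$$\exp\Big(M_1D-\tfrac14M_2D^2+\big(\tfrac19M_3+2\operatorname{Re}\textstyle\sum A^{\alpha_i}\big)D^3\Big)G(U)+O(A^8)+O(\epsilon). \tag{3.5}$$
For $G=F$ the term $O(A^8)$ is absent. Hence, up to $O(\epsilon)$,
$$i\mathcal DU+U_{xx}=\partial_{\bar u}(e^{M_1D}F)(U)-\tfrac14gM_2U, \tag{3.6}$$
$$i\mathcal DA_j=\big(n_j^2+\Gamma_0(\Psi)-2\kappa(\Psi)|A_j|^2+\tfrac13g|A_j|^4\big)A_j+2g\,\partial_{\bar A_j}\operatorname{Re}\textstyle\sum A^{\alpha_i}. \tag{3.7}$$
Note that $\kappa(\Psi)$ is an affine function of the conserved mass.

Up to degree three in $\zeta$, the series $A_j$ is divisible by $\zeta_j$. Divide (3.7) by $A_j$ and project. This gives (3).

Equation (3.7) also gives
$$\mathcal D(|A_j|^2)^\natural=-2g\sum_i\alpha_{ij}\operatorname{Im}(A^{\alpha_i})^\natural+O(\epsilon).$$
Take $j$ in the support of $\alpha_i$ and compare the coefficients of $\zeta^{\alpha_i}$. By (3.4), the right side contributes $i\alpha_{ij}g+O(\epsilon)$. On the left, the quadratic part of $|A_j|^2$ contributes $i\alpha_{ij}G_i+O(\epsilon)$. Its $\zeta^{\alpha_i}$ term contributes the $\mathcal D$-derivative of its coefficient, plus $O(\epsilon)$ by (1) or (2). When $\Lambda'=\Lambda$ that coefficient depends only on $y$, so its derivative vanishes. This proves (4).

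**Proof of (5).** Take $\Lambda'=\Lambda$, $y=0$ and $b=0$. Pass to a subsequence along which all coefficients converge. In the limit (3.6) is exact, and $M_1$ is a constant of motion. By (3.5),
$$\Gamma_2^\natural=\Gamma'(U,M_1)^\natural-\kappa'\sum|a_j|^4+2g'\operatorname{Re}a^{\alpha_0}+\cdots$$
for some invariant functional $\Gamma'$. The dots stand for cubic terms in the actions and terms $O(a^8)$. It remains to prove that $\kappa g_G=\kappa_Gg$ for $G=\Gamma'(U,M_1)^\natural$.

Up to a phase, (3.6) is the flow of $\langle|U_x|^2+e^{M_1D}F(U)\rangle$. Treat $M_1$ as a formal parameter. By (A2), we can normalize this Hamiltonian in the chart $\Phi$, so that $\{p=q=\zeta=0\}$ is formally invariant and foliated by the tori $y=\text{const}$.

The components $p,q,\zeta$ of the series $U$ then vanish. Indeed their term of lowest degree would solve the homogeneous linear equation, which (A2) and $\mu_i\ne0$ forbid. So the actions of $U$ are constants of motion. Solving a cohomological equation in the angles shows that $G$ is a constant of motion plus a $\mathcal D$-derivative of a resonant series.

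For such a derivative, the quartic part is zero and the sextic part is a multiple of $\operatorname{Im}a^{\alpha_0}$. So $\kappa_G=g_G=0$.

For a constant of motion, put $\partial=\sum\alpha_{0j}\partial_{|a_j|^2}$. The equation $\{G,Z^0\}=0$ gives $\partial G_2=0$ in degree six. In degree eight it then gives $g\,\partial G_4=g_G\,\partial Z^0_4$. Apply $\partial$ once more and use (3).

**Proof of (6).** The coefficient of $|\zeta|^2$ in $\Psi$ is smooth uniformly in $\lambda$, and contributes $O(1)$. On the harmonics linear in $\zeta$ we have $\partial_x^{-1}\mathcal D=-\lambda+O(1)$. They contribute to $\Gamma_3^\natural$ the mean of
$$\tfrac12\lambda\big(|V_u|^2-|W_u|^2+|W_{\bar u}|^2\big)+O(1).$$
Finally $|V_u|=|W_u|$ and $W_{\bar u}=2f_2u^3$. ∎

## 4. The model equation

We are in Case II. Given $M>0$, put
$$m=\lambda^{-2s-2},\qquad\varepsilon=4M^2N^{-2s}.$$
Since $s>1$, the number $\varepsilon N^2$ is negligible. Introduce $Y=(\varphi,J)$ and $w=(\psi,\xi)$ by
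$$|a_j|^2=m+\alpha_{0j}J,\quad\varphi=\arg a^{\alpha_0},\qquad|b_j|^2=\varepsilon I_j(\xi),\quad\psi_i=\arg b^{\alpha_i}.$$
The other actions, including $y$, are first integrals of $Z^0$. We call them $\iota$, and call their conjugate angles $\vartheta$.

The *model* is the flow of $Z^0$ in $(Y,w)$, with $\xi$ near the segment $[0,\xi^1]$. All statements below persist if $\iota$ changes by $o(\varepsilon)$.

### 4.1. The pendulum

By Proposition 3.6(1), the $J$-derivative of $Z_A$ at $J=0$ is
$$\sum\alpha_{0j}\big(\Gamma_2^\natural(y)n_j^{-2}+\Gamma_3^\natural(y)n_j^{-3}\big)+O(\lambda^{-4}).$$
By tunability and Proposition 2.5(2), its mean in $\varphi$ vanishes at some $y_0=O(\lambda^{-1/2})$. Fix $y=y_0$. For $|J|\lesssim m^{3/2}$, also in a complex neighbourhood, Proposition 3.6(3)–(4) gives
$$Z_A=\text{const}-6\kappa J^2+2gm^3\cos\varphi+o(m^3).$$
This is a pendulum. It has a saddle $Y_0$, with exponent $\mu_0\asymp m^{3/2}$, and two homoclinic loops. Write $\gamma(Y)$ for $\Gamma_2^\natural$ at $b=0$, and put $\gamma_*=\gamma(Y_0)=\gamma_2+o(1)$.

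**Lemma 4.1.** *On one of the two loops, $K=\int(\gamma(Y(t))-\gamma_*)\,dt$ satisfies $|K|\gtrsim m^{3/2}$.*

*Proof.* With $G=\Gamma_2^\natural$, we have
$$\gamma=\text{const}+c_1J-6\kappa_GJ^2+2g_Gm^3\cos\varphi+c_2m^3\sin\varphi+o(m^3),$$
where $c_1,c_2$ are bounded. On either separatrix of the limiting pendulum, $6\kappa J^2=2gm^3(\cos\varphi-\cos\varphi_0)$ and $\int\sin\varphi\,dt=0$. So the terms other than $c_1J$ contribute $Cm^{3/2}(\kappa g_G-\kappa_Gg+o(1))$, with the same $C\ne0$ on both loops. The bracket is bounded away from zero by (3.1) and Proposition 3.6(5). The contributions of $c_1J$ on the two loops have opposite signs, so on one loop there is no cancellation. ∎

### 4.2. The separatrix map

Put $\delta_i=\delta_{\alpha_i}(\hat n)$ and $\Theta_i(\xi)=\prod_{j\in\operatorname{supp}\alpha_i}I_j(\xi)^{1/2}$. By Proposition 3.6(2),
$$N^2\dot\psi_i=-\delta_i\gamma(Y),\qquad\varepsilon^{-2}\dot\xi_i=-2\Theta_i\operatorname{Im}(G_i(Y)e^{i\psi_i}), \tag{4.1}$$
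up to negligible terms. Define
$$\varsigma=\varepsilon^3N^{-2},\qquad\varrho=\varsigma^{1/2}N^{1/4}\lesssim N^{-15/4}.$$

For frozen $w$, the function $Z^0$ has a saddle at distance $O^*(\varepsilon)$ from $Y_0$. Let $e(w)$ be its critical value, and put $h=Z^0-e$. The Morse lemma with parameters gives coordinates $v=(v_+,v_-)$ in which $h=v_+v_-$. We choose them so that the loop of Lemma 4.1 leaves along $v_+>0$.

The derivatives of these coordinates in $\xi$ and $\psi$ are $O^*(\varepsilon N^{-2})$ and $O^*(\varepsilon^3)$. Also $\dot h=-\dot e$ vanishes at $v=0$. Hence
$$\dot v_\pm=\pm\hat\mu(v,w)v_\pm+O^*(\varsigma),\qquad\dot h=O^*(\varsigma|v|), \tag{4.2}$$
with $\hat\mu=\mu_0+O^*(\varepsilon+|v|)$ and $\partial_w\hat\mu=O^*(\varepsilon N^{-2})$. All terms are holomorphic, so Cauchy's estimates apply to them.

The *box* is $\{|v_\pm|\le\varrho\}$. Orbits enter it transversally through $|v_-|=\varrho$ and leave it transversally through $|v_+|=\varrho$. An orbit with $|v_+|\gtrsim|K|\varsigma/\varrho$ leaves in time $O^*(1)$. An orbit which stays for a time at least $N$ has $v_+=O^*(\varsigma)$ at entry and $v_-=O^*(\varsigma)$ at exit.

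Let $\varepsilon\varpi_i(\xi)$ be the $\xi_i$-derivative of the mean of $e$ in $\psi$. Define the corrected actions
$$\Xi_i=\xi_i+2\varepsilon^2\Theta_i\operatorname{Re}(G_i(Y_0)e^{i\psi_i})/\varpi_i(\xi)=\xi_i+o(1).$$
In the box, $\dot\psi_i=-\varpi_i+O^*(\varepsilon^2+\varrho N^{-2})$ and $Y-Y_0=O^*(\varepsilon)$. Therefore
$$\dot\Xi=O^*(\varepsilon^3)\quad\text{in the box}. \tag{4.3}$$

**Proposition 4.2.** *An orbit leaving through $v_+=\varrho$ with data $(h,w)$, where $|h|\le\varrho^2/4$, re-enters the box after a time $O^*(1)$. At re-entry,*
$$w'=w+O^*(N^{-2}),\qquad h'=h-2gK\varsigma\big(\mathcal M(w)+o(1)\big),\qquad\mathcal M=\sum\delta_i\Theta_i\sin\psi_i,$$
$$\Xi_i'=\Xi_i+\frac{2gK\varepsilon^2}{\gamma_*}\big(\Theta_i\sin\psi_i+o(1)\big).$$
*These estimates remain valid after applying $\partial_w$ or $\varrho^2\partial_h$.*

*Proof.* Along the loop use successively $v_+$, $\varphi$ and $v_-$ as the real independent variable. Since $\varrho\gg\varsigma$, this gives a differential equation for $(h,w,t)$. It is holomorphic for $|h|<\varrho^2$ and for $w$ in a fixed complex neighbourhood. The total time is $O^*(1)$, and $h$ and $w$ change by $O^*(\varsigma)$ and $O^*(N^{-2})$.

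From (4.1), up to negligible terms,
$$\varsigma^{-1}\dot h=-2\sum\delta_i\Theta_i\big(g\gamma(Y)\sin\psi_i-\gamma_*\operatorname{Im}(G_ie^{i\psi_i})\big),$$
$$\varepsilon^{-2}\dot\Xi_i=2\Theta_i\big(g\gamma(Y)\gamma_*^{-1}\sin\psi_i-\operatorname{Im}(G_ie^{i\psi_i})\big).$$
With a negligible error, we may freeze $w$ and integrate along the loop of $Z_A$. By Proposition 3.6(4), $\int(G_i-g)\,dt$ is negligible. Negligible errors are $o(K)$ by Lemma 4.1. Cauchy's estimate gives the last claim. ∎

## 5. The new torus

**Proposition 5.1.** *Let $L$ be given, and take $R$ and then $\lambda$ large.*

*In Case I there is a tunable admissible torus on which $\|X\|_1=o(1)$, with exponents $\mu_i+o(1)$.*

*In Case II there is an admissible torus $\mathcal T'$, with smallest exponent $\mu_0(1+o(1))$, on which $\|u\|_{H^s}>M$. On $\mathcal T'$ the outer variables are $O(N^{-10L})$ in $\|\cdot\|_1$. Moreover $\iota$ is within $o(\varepsilon)$ of its value in Section 4, $\xi=o(1)$, and $Y-Y_0=O^*(\varepsilon)$.*

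*Proof.* In Case I, $Z$ already depends only on actions. We take $|\zeta|^2\asymp\lambda^{-2s-2}$ and $y$ near $0$, and go directly to Step 4.

In Case II we first normalize further. By Lemma 2.3, brackets of resonant monomials are resonant, up to terms which can be put into $H_3$.

**Step 1.** We remove the exchanges which contain no factor $b$, treating $y=O(\lambda^{-1/2})$ as a parameter. Their divisors are $\asymp\lambda^{-2}$, by Propositions 2.5(1) and 3.6(1). Each division costs $\lambda^2$ and gains a factor $|a|^2$. So the procedure has bounded coefficients in the variable $\lambda a$, and leaves a remainder of arbitrarily high order in $\lambda\sqrt m$. The generators are quadratic in $z$. They leave $Z^0$ unchanged, and change the coefficients of the $|z_k|^2$ by $o(1)$ in $C^1$ of the actions.

**Step 2.** On $\Lambda_A$ use $Y$, five of the angles $\arg a_j$, and their conjugate actions $y_A$. Write $Z=Z'+Z''$, where $Z'$ is the part depending only on $Y$ and on
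$$\mathcal I=(y,\ y_A,\ |b_j|^2,\ |z_k|^2,\ p_iq_i).$$
Let $(p_0,q_0)$ be linear symplectic coordinates diagonalizing the saddle $Y_0$. Give weight one to $p_0,q_0,p,q,b,z$, and weight two to the deviations of $y$ and $y_A$.

The system $Z'$ has one degree of freedom. Its Birkhoff normal form, with parameters $\mathcal I$, is a function of $p_0q_0$ and $\mathcal I$ up to any fixed weight. At $p_0q_0=0$ this function is the critical value $\mathcal E(\mathcal I)$. The cost is a factor $O^*(1)$ per unit of weight.

**Step 3.** All terms of $Z''$ have weight at least four. We remove every monomial which is not a function of $p_0q_0$ and $\mathcal I$. The divisors are as follows.

* For unequal powers of $p_0$ and $q_0$, they are at least $\mu_0$.
* For an exchange involving $\Lambda_A$, they are $\asymp\lambda^{-2}$.
* In all other cases they are $\asymp N^{-2}$, by Propositions 2.5(1) and 3.6(2). Here we use that $\mathcal D$-derivatives vanish at $Y_0$.

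There is no term of weight three. So the coefficients of weight $l\geq4$ in the Hamiltonian are $O(\lambda^{C_0l}N^{l-4})$, with $C_0=C_0(s)$. We work where the variables of weight one and two are $O(\sqrt\varepsilon)$ and $O(\varepsilon)$. Since $\varepsilon N^2$ is negligible, the remainder there can be made smaller than any given power of $N^{-1}$.

The new integrable terms have weight at least six. They are $O^*(N^2\varepsilon^3)$, so their second derivatives in $\mathcal I$ are $o(1)$. On the tori where $p_0$, $q_0$ and the outer variables vanish, this step moves $\mathcal I$ and $Y$ by $O^*(N^2\varepsilon^2+\varepsilon^{3/2})$. By Cauchy's estimate, the mean of $\Gamma_0$ over these tori is therefore $o(1)$-close in $C^1$ to $\Gamma_0^\natural$ evaluated at the saddle.

**Step 4.** Use action-angle variables for the remaining inner modes. Let the actions $(y,y_A,|b|^2)$ range over a cube of side $\mathcal B^{-1}=N^{-2s-3}$ around their chosen values. In Case I the actions are $(y,|\zeta|^2)$. Let $\hat\omega$ be the frequency vector minus $\Gamma_0^\natural\mathbf 1$.

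By Proposition 3.6(3), its new components are $n_j^2-2\kappa|\zeta_j|^2$, up to $o(1)$ in $C^1$. To the same accuracy the saddle is given by $\sum\alpha_{0j}|a_j|^2=0$. On that hyperplane, $y_A$ and the five corresponding $|a_j|^2$ determine each other linearly.

So the derivative of $\hat\omega$ is, up to $o(1)$, a constant block triangular matrix. Its diagonal blocks are invertible, by (A4) and $\kappa\ne0$. Its inverse and the derivatives of the normal frequencies have bounds depending only on $\mathcal T$ and $\Lambda$.

By conservation of mass, a divisor in (A2) equals $\ell\cdot\hat\omega+\sum\pm(\Omega_k-\Gamma_0^\natural)$. There is thus $\ell_1$, independent of $R$, such that for $|\ell|>\ell_1$ the divisor has derivative $\gtrsim|\ell|$ in a fixed direction. For $|\ell|\le\ell_1$ it is $\gtrsim N^{-2}$, by the proof of Proposition 3.5 and by Step 3.

Theorem A.1 now gives (3.2) and (A2) on a parameter set of positive measure, with corrections smaller than any given power of $N^{-1}$. Condition (A4) follows from the derivative just computed. The new $\omega-\gamma_0\mathbf 1$ is bi-Lipschitz in the parameter, so (A3) holds almost everywhere. All our maps have derivative $\mathrm{Id}+o(1)$ in $z$, so (A1) persists. The new torus is $o(1)$-close to $\mathcal T$ in $H^1$, hence lies in $\mathcal N$.

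In Case I, tunability follows from Proposition 3.6(6). In Case II, $\sum|n_j|^{2s}|b_j|^2\ge2M^2-o(1)$. By Lemmas 3.1 and 3.4, the Fourier coefficient of $u$ at $n_j$ has modulus $|b_j|+o(N^{-s})$. So $\|u\|_{H^s}>M$. ∎

## 6. Proof of Theorem 1.1

We construct growth as $t\to-\infty$, and reverse time at the end.

**Proposition 6.1.** *In Case II, for large $\lambda$, there is a solution in $W^u(\mathcal T')$ which satisfies, in the chart of $\mathcal T$,*
$$\sup_{t\le0}\|X(t)\|_0=o(1),\qquad\sup_{t\le0}\|X(t)\|_1\le4M,\qquad\|X(0)\|_1\le4M\eta_0 .$$

Here $\eta_0<1$ is the constant of Lemma 2.4. The proof occupies Sections 6.1–6.3. In it, $L$ is large compared with the exponents $C$ in the factors $N^C$ below, which do not depend on $L$ or $R$.

### 6.1. Reduction to the model

Use the coordinates of Section 3.4 and the norm $\|\cdot\|_\nu$ with $\nu=N^{-s}$. Cut off the nonlinear part of the vector field outside $\|X\|_\nu\le\lambda^{-1/3}$ by radial retraction. Its Lipschitz constant is then $o(1)$, and for large $R$ the remainder of Proposition 3.5 is $O(N^{-10L})$.

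The Lyapunov–Perron contraction, with weight $e^{-\mu|t|/2}$, gives an invariant centre manifold. It is a $1$-Lipschitz graph of $(p,q)$ over $(\theta,y,\zeta)$, and it contains $\mathcal T'$. All orbits below lie on it, in the region where the cutoff is inactive.

Let $\mathfrak o=|p|+|q|+\|z\|_\nu$. The outer components of the nonlinearity are $O(\lambda^{-1/3}\mathfrak o+N^{-10L})$. So the same weighted estimate gives $\mathfrak o\lesssim\|z\|_\nu+N^{-10L}$ on the centre manifold.

The part of $Z$ quadratic in $z$ is real and diagonal, except for a Hermitian matrix on the boundedly many modes which occur in exchanges. We use the $\ell^2$ norm on those modes. Then
$$\tfrac d{dt}\|z\|\lesssim\mathfrak o^2+N^{-10L}.$$
Thus, if $\|z\|\le N^{-5L}$ initially, both $\mathfrak o$ and the variation of $\iota$ stay below $N^{-4L}$ for a time $N^L$. During this time $(Y,w)$ solves the model with a forcing $\mathcal F=O(N^{-3L})$.

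Let $\Delta$ denote the difference of two nearby such orbits at equal times, and put
$$\Delta_*=N^L|\Delta\iota|+N^{-L}|\Delta\vartheta|+\|\Delta z\|.$$
The model does not depend on $\vartheta$, and $Z+H_3$ has no term linear in the outer variables. Hence
$$|\Delta\mathcal F|+\tfrac d{dt}\Delta_*\le N^{-L/2}(|\Delta Y|+|\Delta w|+\Delta_*). \tag{6.1}$$
Here and below, derivatives of norms are upper derivatives.

### 6.2. Motion in the box

Put $\|\Delta\|'=N^{-3}|\Delta v_-|+\varrho N^{-1}|\Delta w|+\Delta_*$. By (4.1), (4.2) and (6.1), there is a negligible $\epsilon$ such that, in the box and slightly beyond,
$$\Big|\frac d{dt}\Delta v_+-\mu_0\Delta v_+\Big|\le\epsilon(|\Delta v_+|+\|\Delta\|'),\qquad\frac d{dt}\|\Delta\|'\le\epsilon(|\Delta v_+|+\|\Delta\|'). \tag{6.2}$$
For instance, $\Delta v_-$ and $\Delta w$ act on $\Delta v_+$ with weighted coefficients $O^*(\varrho N^3)$ and $O^*(\varepsilon/N+\varsigma N/\varrho)$. So each half of the cone $|\Delta v_+|\ge\|\Delta\|'$ is forward invariant, and inside it $\Delta v_+$ grows at rate $\mu_0(1+o(1))$.

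Let $C_2$ be a constant, chosen in Section 6.3. An *exit family* is a continuous arc of solutions in $W^u(\mathcal T')$ with these properties:

* each solution leaves the box through $v_+=\varrho$, at a time $T$, after a stay of length at least $N$;
* during this stay, differences of nearby solutions lie in one fixed half of the cone;
* $T$ covers an interval of length $C_2N^2$.

At the exit $\Delta T=-(1+o(1))\Delta v_+/(\mu_0\varrho)$, so $T$ parametrizes the family.

Contributions from the start of the stay are exponentially small compared with the final $\Delta v_+$. Integrating the equations for $\Delta v_-$, $\Delta w$, $\Delta h$ and $\Delta_*$, in this order, we find at the exit
$$\Delta v_-=O(\Delta v_+),\quad\Delta w=O^*(N^{-2}\Delta v_+),\quad\Delta h=O^*(\varsigma\Delta v_+),\quad\Delta_*\le N^{-L/3}|\Delta v_+|.$$
Now add the motion during the time $\Delta T$. The exit data satisfy, in the sense of difference quotients,
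$$\frac{d\psi}{dT}=-N^{-2}(\gamma_*\delta+o(1)),\qquad\frac{d\xi}{dT}=o(N^{-2}),\qquad h,\ \frac{dh}{dT}=O^*(\varsigma\varrho), \tag{6.3}$$
where $\delta=(\delta_i)$.

**A first exit family.** By (4.2), $|v|=O^*(\varsigma)$ on $\mathcal T'$. Take an orbit in $\mathcal T'$, and displace it in $v_+$ at time $-T_0$. Choose the displacement so that $\Delta v_+(0)$ has a prescribed value $\sigma\in(0,N^{-10L}]$. By (6.2), the difference is $O(\sigma e^{0.9\mu_0t})$ on $[-T_0,0]$.

Two such orbits, with the same $\sigma$ and starting times $-T_0'<-T_0$, have a difference which is zero or outside the cone throughout $[-T_0,0]$. By (6.2) it is $O(e^{(2\epsilon-0.9\mu_0)T_0})$ at time $0$. So these orbits converge as $T_0\to\infty$.

The limits form an arc in $W^u(\mathcal T')$ with differences in the cone. Their exit time tends to infinity as $\sigma\to0$. A subarc is therefore an exit family, and on it $\Xi=o(1)$.

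### 6.3. Choice of the waiting times

Fix a small constant $c_*$ with the sign of $gK/\gamma_*$, and then $0<\eta_1\ll|c_*|$. Their sizes depend only on $\mathcal T$ and on the data of Lemma 2.4. Define
$$\psi^0_i(\xi)=\arcsin\big(c_*\xi_i^1/\Theta_i(\xi)\big).$$
By Lemma 2.4, $\mathcal M(\psi^0,\xi)=c_*\sum\delta_i\xi_i^1=0$.

By Proposition 2.5(1), the vector $\delta$ satisfies no integer relation up to an order which we may take as large as we wish. Hence there is $C_2$ such that every segment of the linear flow with velocity $\gamma_*\delta$ and duration $C_2/2$ is $\eta_1^2$-dense in $\mathbb T^r$.

Take an exit family. By (6.3), it contains a solution in its middle half, with exit time $T_1$, for which $|\psi-\psi^0|\le2\eta_1^2$. Restrict the family to $|T-T_1|\le\eta_1N^2$. On this window
$$N^2\frac{d\mathcal M}{dT}=-\gamma_*\sum\delta_i^2\Theta_i\cos\psi_i+o(1)$$
is bounded away from zero. At the two ends, $\mathcal M$ has opposite signs and size $\gtrsim\eta_1$.

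A trip along the loop lasts $O(\mu_0^{-1}\log N)$, so it amplifies errors by at most $N^C$. By (6.1), Proposition 4.2 therefore applies to the true orbits and to their differences. It has three consequences.

**(a) The actions advance.** Every orbit of the window satisfies
$$\Xi'-\Xi=\frac{2gKc_*\varepsilon^2}{\gamma_*}\big(\xi^1+O(\eta_1/|c_*|)\big). \tag{6.4}$$

**(b) All waiting times occur.** At the two ends of the window, $h'$ has opposite signs and size $\gtrsim|K|\varsigma$. These two orbits leave the box in time $O^*(1)$, through opposite faces. Leaving through a given face before a given time is an open condition, and the exit time is continuous. By connectedness, there is a subarc which leaves through $v_+=\varrho$ and whose stays fill the interval $[N,(C_2+1)N^2]$.

**(c) The cone condition is recovered.** By (6.3) and Proposition 4.2, $dh'/dT$ has a fixed sign and size $\asymp|K|\varsigma N^{-2}$. The entry time is Lipschitz in $T$ with bounded constant. On the subarc of (b), $\dot v_+=O^*(\varsigma)$ at entry. So the equal-time differences at entry satisfy
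$$|\Delta v_+|\asymp|K|\varrho N^{-5/2}|\Delta T|,\qquad\Delta v_-=O^*(\varrho\,\Delta T),$$
$$\Delta w=O^*(N^{-2}\Delta T),\qquad\Delta_*\le N^{C-L/3}|\Delta T|.$$
Thus $\|\Delta\|'=O^*(\varrho N^{-3}\Delta T)$, and the differences lie in one fixed half of the cone.

By (b) and (c), the subarc is again an exit family, and we can repeat the construction. During each stay $\Xi$ changes by $O^*(\varepsilon^3N^2)=o(K\varepsilon^2)$, by (4.3).

By (6.4), $\xi$ follows the segment $[0,\xi^1]$ with error $O(\eta_1/|c_*|)+o(1)$. It reaches the end after $O^*(\varepsilon^{-2})$ loops. This takes a time $O^*(N^2\varepsilon^{-2})<N^L$, so Section 6.1 applies throughout.

For small $\eta_1$, Lemma 2.4 shows that $\sum|n_j|^{2s}|b_j|^2$ stays below $12M^2$ and ends below $8M^2\eta_0^2$. All other components of $X$ are $o(1)$ in $\|\cdot\|_1$. We return to the chart $\Phi$ by Lemma 3.1, and shift the final time to $0$. This proves Proposition 6.1. ∎

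### 6.4. The chain of tori

**Proposition 6.2.** *Let $\mathcal T$ be admissible, $u\in W^u(\mathcal T)$ and $M,\eta>0$. There are an admissible torus $\mathcal T'$ on which the $H^s$ norm exceeds $M$, a solution $u'\in W^u(\mathcal T')$, and $T>0$, such that*
$$\sup_{-T\le t\le0}\|u'(t)-u(t)\|_{H^s}<\eta,\qquad\sup_{t\le-T}\operatorname{dist}_{\ell^1}(u'(t),\mathcal T)<\eta. \tag{6.5}$$

*Proof.* Suppose that we have admissible tori $\mathcal T_n$, with smallest exponent at most $\mu+o(1)$ when $d'>0$. Suppose also that there are solutions $U_n\in W^u(\mathcal T_n)$ which satisfy, in the chart of $\mathcal T$,
$$\sup_{t\le0}\|X_n(t)\|_0\to0,\qquad\sup_{t\le0}\|X_n(t)\|_1\le4M,\qquad\|X_n(0)\|_1\to0. \tag{6.6}$$
We show that (6.5) then holds with $\mathcal T'=\mathcal T_n$ for some large $n$.

For small $\nu=\nu(M)>0$, the whole past of $U_n$ lies in a small $\|\cdot\|_\nu$-neighbourhood of $\mathcal T$. There the nonlinearity of (3.2) has a small Lipschitz constant, by Lemma 3.1.

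Let $U(t)$, $t\le0$, be any solution in this neighbourhood, and let $p^0$ be small. There is a unique nearby solution whose difference from $U$ is $O(e^{\mu t/2})$ and has $p$-component $p^0$ at time $0$. To find it, integrate the $p$-component of the difference from $0$ and all other components from $-\infty$. The resulting map is a contraction for both weights $e^{-\mu t/2}$ and $e^{-3\mu t/4}$. So the difference is uniformly $O(e^{3\mu t/4})$, and it depends continuously on $U$ under locally uniform convergence.

After a shift of time, $u$ is obtained in this way from an orbit $U$ in $\mathcal T$ and some $p^0$. By (A3), the backward flow and the phase rotations together have dense orbits on $\mathcal T$. So we can rotate the $U_n$, shift them into the past and pass to a subsequence, so that $U_n(0)\to U(0)$ and (6.6) still holds.

Let $u_n$ be the solution obtained from $U_n$ and $p^0$. It belongs to $W^u(\mathcal T_n)$ and converges to $u$ in $H^s$ on bounded time intervals. Its $\ell^1$ distance to $\mathcal T$ is $O(e^{3\mu t/4})+o(1)$. This gives (6.5) for any large $T$, once $n$ is large.

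We use this argument twice. First take the tori of Case I, with $U_n$ an orbit in $\mathcal T_n$. This replaces $\mathcal T$ by a tunable torus. Then apply Case II to that torus, with $\eta_0\to0$. Proposition 6.1 gives (6.6), and Proposition 5.1 gives the lower bound $M$. ∎

*Proof of Theorem 1.1.* By density, we may assume that the circle $\mathcal T_0$ of plane waves is admissible (Example 3.3). Let $u_0$ be the solution with datum $\sqrt\rho$.

The sets $\mathcal O_i=\{u:\|u\|_{H^s}>i\}$ are open in $\ell^1$. We construct admissible tori $\mathcal T_j$, solutions $u_j\in W^u(\mathcal T_j)$ and times $T_j$ such that
$$\mathcal K_{ij}=\mathcal T_j\cup\{u_j(t):t\le-T_i\}\subset\mathcal O_i\qquad(1\le i\le j).$$

Suppose this is done up to $j$. The sets $\mathcal K_{ij}$ are compact in $\ell^1$. Apply Proposition 6.2 with $M=j+1$. Take the tolerance below $2^{-j-2}\eta$, and much smaller than the distance from each $\mathcal K_{ij}$ to the complement of $\mathcal O_i$.

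By (6.5), the inclusions persist for $u_{j+1}$. They also hold for $\mathcal T_{j+1}$, which consists of the phase rotations of the backward limit set of $u_{j+1}$. Since $\mathcal T_{j+1}\subset\mathcal O_{j+1}$, we can choose $T_{j+1}$.

The data $u_j(0)$ converge in $H^s$ to a point at distance less than $\eta$ from $\sqrt\rho$. Let $u$ be the solution with this datum. By continuous dependence, $\|u(t)\|_{H^s}\ge i$ for all $t\le-T_i$. The solution $\overline{u(-t)}$ has the required properties. ∎

## Appendix A. A KAM theorem

We follow the classical scheme [16]. As in [11], conservation of momentum keeps the normal form diagonal.

**Theorem A.1.** *Fix $d,d',\sigma,\ell_1$. There is $L_0$ such that the following holds for large $\mathcal B$ and $\epsilon\le\mathcal B^{-L_0}$.*

*Let $H_\iota$ be a real invariant Hamiltonian of the form (3.2), plus a perturbation bounded by $\epsilon$. Assume that it is holomorphic for $|\operatorname{Im}\theta|<\sigma$, $\|X\|_0<\mathcal B^{-1}$, and $\iota$ in the $\mathcal B^{-1}$-neighbourhood of a cube in $\mathbb R^d$ of side $\mathcal B^{-1}$. Assume also:*

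* *$\mathfrak p$, $\omega$, $\mathsf T$, $\mu_i$, $\Omega_k-k^2$ and the cubic term are bounded by $\mathcal B$;*
* *on the cube, $\mu_i\ge\mathcal B^{-1}$ and $|\mu_i-\mu_j|\ge\mathcal B^{-1}$ for $i\ne j$;*
* *on the cube, each divisor in (A2) has modulus at least $\mathcal B^{-1}$ if $|\ell|\le\ell_1$, and otherwise has derivative at least $|\ell|/\mathcal B$ in a fixed direction.*

*Then, for $\iota$ in a set of positive measure, an equivariant canonical map of the half-size domain brings $H_\iota$ to the form (3.2), with (A2). The displacement of this map and the corrections to the normal form are $O(\sqrt\epsilon)$, as are their Lipschitz constants in $\iota$.*

*Proof.* Put $\epsilon_n=\epsilon^{(3/2)^n}$, $K_n=4^n(\log\epsilon)^2$ and $K_{-1}=-1$. At step $n$ the perturbation is bounded by $\epsilon_n$. Discard the real parameters for which a current divisor in (A2), with $K_{n-1}<|\ell|\le K_n$, has modulus below $\mathcal B^{-6}(1+|\ell|)^{-d-2}$. Work on the complex $(\mathcal BK_n)^{-d-10}$-neighbourhood of the remaining set. There all conditions imposed so far hold up to a factor two.

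Let $H_0$ be the normal form without $\frac12\mathsf Ty\cdot y$ and the cubic term. The bracket with $H_0$ multiplies each monomial by its divisor. The bracket with the two omitted terms raises the degree in $X$. So the homological equations in degrees $0,1,2$, for $|\ell|\le K_n$, can be solved successively.

By invariance, the only monomials which cannot be removed are $1$, $y_i$, $y_iy_j$, $p_iq_i$ and $|\zeta_k|^2$. We add them to the normal form. The other divisors are either those of (A2), or have a real part $\gtrsim\mathcal B^{-1}$.

Shrink the domain by a fraction $2^{-n-3}$. The generator and its vector field are then bounded by $(\mathcal BK_n)^C\epsilon_n$. Put the terms of degree at least three into the cubic term. The new perturbation is at most
$$(\mathcal BK_n)^C\big(\epsilon_n^2+\epsilon_ne^{-c2^{-n}K_n}\big)\le\epsilon_{n+1}.$$
All increments are $O(\epsilon_n^{3/4})$ on the complex parameter set. By Cauchy's estimate, their Lipschitz constants on the real set are $O(\epsilon_n^{2/3})$. So the scheme converges, with the stated bounds.

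It remains to estimate the discarded set. Given $\ell$, conservation of momentum determines the only index, or fixes $k\pm k'$. Hence only $O(\mathcal B(1+|\ell|))$ distinct divisors can have modulus below one. Those with $|\ell|\le\ell_1$ discard nothing. By the derivative bound, which survives the Lipschitz corrections, each other divisor discards a fraction $O(\mathcal B^{-4}|\ell|^{-d-3})$ of the cube. The total fraction is $O(\mathcal B^{-3})<1$. ∎
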